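\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\mix}{\mathrm{mix}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Dax}{Dax}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\eul}{eul}
\DeclareMathOperator{\inte}{int}

\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Double curves and light bulbs:\\ surfaces of any genus with duals in 4--manifolds}
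\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schneiderman and Teichner classified, up to isotopy, homotopic 2--spheres that share a framed dual sphere. We do this for all compact connected oriented surfaces, in oriented 4--manifolds with any fundamental group, provided that removing the dual does not change the fundamental group. For spheres this condition is automatic. The complete invariant records the double curves of a homotopy in the abelianized stabilizers of pairs of lifts to the universal cover. With no condition on the dual, we classify surfaces up to isotopy fixing the dual, and also up to isotopy after a single connected sum with $S^2\times S^2$.
\end{abstract}

\maketitle

\section{Introduction and results}

Manifolds are smooth and oriented throughout. An embedded 2--sphere $G$ in a 4--manifold $M$ is a \emph{dual} for a surface if its normal bundle is trivial and it meets the surface in one transverse point. Gabai \cite{Gab1} proved that homotopic spheres with a common dual are isotopic when $\pi_1M$ has no 2-torsion. We begin from the version of this light bulb theorem that Schneiderman and Teichner gave for all fundamental groups.

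\begin{theorem*}[{\cite[Thm.~1.1]{ST}}]
Let $F:S^2\hra M$ have a dual $G$, and let $T_M$ be the set of elements of order two in $\pi_1M$. The isotopy classes of spheres homotopic to $F$ and dual to $G$ correspond bijectively to $\F_2T_M/\mu_3(\pi_3M)$, where $\mu_3$ is the self-intersection invariant of 3--spheres in $M\times\R^2$.
\end{theorem*}

We replace the sphere by an arbitrary compact connected surface $\Sigma$. Let $M$ be connected and let $F:\Sigma\hra M$ be a neat embedding with a dual $G\subset\inte M$. If $\Sigma$ has boundary, all maps, homotopies and isotopies are fixed near $\partial\Sigma$. As in \cite{ST}, put
\[
\cR^G_{[F]}:=\{F':\Sigma\hra M\mid F'\text{ is homotopic to $F$ and has $G$ as a dual}\}/\text{isotopy in }M .
\]
The dual $G$ is \emph{$\pi_1$-negligible} if $\pi_1(M\sm G)\to\pi_1M$ is an isomorphism. Equivalently, some immersed sphere meets $G$ in one transverse point.

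Write $\pi=\pi_1M$ and $\Lambda=F_*(\pi_1\Sigma)$. The lifts of $F$ to the universal cover, which we call \emph{sheets}, form the $\pi$-set $\cS\cong\pi/\Lambda$. Let $\cS^{(2)}$ be the set of unordered pairs of distinct sheets. The role of $\F_2T_M$ is taken by the abelian group
\[
\bA_F:=H_1\big(\pi;\Z[\cS^{(2)}]\big)\;\cong\bigoplus_{\{\sigma,\sigma'\}\in\cS^{(2)}/\pi}\Stab_\pi\{\sigma,\sigma'\}^{\mathrm{ab}} .
\]
The stabilizer of $\{\Lambda,g\Lambda\}$ contains $\Lambda\cap g\Lambda g^{-1}$, with index two if $\Lambda g\Lambda=\Lambda g^{-1}\Lambda$ and index one otherwise.

In a generic homotopy $h$ from $F$ to another embedding, the double points between distinct sheets trace out oriented circles. Each circle determines a pair of sheets and an element of its stabilizer. The sum of these elements is our invariant $\delta(h)\in\bA_F$. On self-homotopies it is a homomorphism $\delta:\pi_1(\Map(\Sigma,M),F)\to\bA_F$, and we write $\delta(F,F')$ for the class in the cokernel of any homotopy from $F$ to $F'$.

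\begin{thm}\label{thm:main}
If $G$ is $\pi_1$-negligible, then
\[
\delta(F,\cdot):\cR^G_{[F]}\longrightarrow \bA_F\big/\delta\big(\pi_1(\Map(\Sigma,M),F)\big)
\]
is a bijection. If two surfaces have the same invariant and agree near $G$, then, after one of them is reparametrized by a diffeomorphism isotopic to the identity, they are related by an isotopy supported away from $G$.
\end{thm}

A dual of a sphere is always $\pi_1$-negligible. In that case $\Lambda=1$, a pair $\{1,g\}$ has nontrivial stabilizer exactly when $g$ has order two, and $\bA_F=\F_2T_M$. The invariant $\delta$ is then the count of double circles that is identified with the Freedman--Quinn invariant in \cite[\S4.4]{ST}, and we recover the theorem above.

For a disk we again have $\bA_F=\F_2T_M$. Schwartz \cite{Sch} showed that homotopic disks with a common $\pi_1$-negligible dual and vanishing Freedman--Quinn invariant are isotopic up to adding self-referential tubes. By Theorem~\ref{thm:main} the tubes are not needed.

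\begin{rem}
Some condition on $G$ is necessary in Theorem~\ref{thm:main}. For $\Sigma\times pt\subset\Sigma\times S^2$ the group $\bA_F$ is zero, but for closed $\Sigma$ of positive genus Lin, Wu, Xie and Zhang \cite{LWXZ} found infinitely many isotopy classes dual to $pt\times S^2$ in one homotopy class. They classify the surfaces dual to $pt\times S^2$, and You \cite{You} treats sphere bundles over surfaces. For general $M$ and closed surfaces of positive genus, the light bulb theorem available so far is Gabai's \cite[Thms.~9.7, 10.1]{Gab1}. It assumes that $\pi$ has no 2-torsion and that $\pi_1(F\sm G)\to\pi_1(M\sm G)$ is trivial, which forces $G$ to be $\pi_1$-negligible and $\Lambda=1$.
\end{rem}

\subsection{Consequences of Theorem~\ref{thm:main}}

Recall that $\Lambda$ is \emph{malnormal} if $\Lambda\cap g\Lambda g^{-1}=1$ for all $g\notin\Lambda$.

\begin{cor}\label{cor:unique}
Homotopic surfaces with a common $\pi_1$-negligible dual are isotopic if $\Lambda=\pi$, and also if $\Lambda$ is malnormal and $\pi$ has no 2-torsion.
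\end{cor}

\begin{cor}\label{cor:top}
Smooth surfaces with a common $\pi_1$-negligible dual are smoothly isotopic if they are topologically isotopic.
\end{cor}

Cha and Kim proved the analogue of Corollary~\ref{cor:top} for spheres \cite{CK1} and for surfaces with a dual in $\partial M$ \cite{CK2}.

In positive genus, torsion in $\pi$ is not the only source of obstructions. Niu \cite{Niu} found homotopic, non-concordant surfaces with a common dual in manifolds with torsion-free fundamental group. Our invariant can also have infinite order, and it can be invisible in dimension five, in contrast with the case of spheres \cite[Cor.~1.5]{ST}.

\begin{cor}\label{cor:example}
Let $\Sigma$ be closed of genus at least two. Let $M=(\Sigma\times T^2)\#(S^2\times S^2)$, $F=(\Sigma\times pt)\#(S^2\times pt)$ and $G=pt\times S^2$. Then
\[
\cR^G_{[F]}\;\cong\bigoplus_{(\Z^2\sm 0)/\pm}H_1(\Sigma).
\]
All these surfaces are isotopic in $M\times\R$. They remain pairwise non-isotopic, even topologically, after connected sum of $M$ with any closed simply connected 4--manifold.
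\end{cor}

\subsection{One stabilization is enough}

After stabilizing $M$ once, the duals need not be $\pi_1$-negligible, embedded or common. An \emph{immersed dual} for $F$ is an immersed sphere meeting $F$ in one transverse point. One exists exactly when the meridian of $F$ is null-homotopic in $M\sm F$. Connected sums are formed away from the surfaces.

\begin{thm}\label{thm:stable}
Let $F,F':\Sigma\hra M$ be homotopic, with immersed duals $R$ and $R'$. Let $Y$ be $S^2\times S^2$ if $R\cdot R$ is even, and the twisted $S^2$-bundle over $S^2$ if $R\cdot R$ is odd. The following are equivalent.
\begin{enumerate}
\item $\delta(F,F')=0$.
\item $F$ and $F'$ are smoothly isotopic in $M\#Y$.
\item $F$ and $F'$ are topologically isotopic in $M\#V$ for some closed simply connected smooth 4--manifold $V$.
\end{enumerate}
In particular, homotopic surfaces with any common dual are isotopic in $M\#(S^2\times S^2)$ if and only if $\delta(F,F')=0$.
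\end{thm}

For closed surfaces in simply connected $M$, this is the theorem of Auckly, Kim, Melvin, Ruberman and Schwartz \cite{AKMRS}. Galvin, Orson and Powell \cite{GOP} ask whether topologically isotopic surfaces are always smoothly isotopic after stabilization, and prove this under additional hypotheses. For oriented surfaces with an immersed dual of even square, Theorem~\ref{thm:stable} gives a positive answer for every fundamental group, using one summand.

\subsection{Isotopy of surfaces with duals in the boundary}

Now let $F:\Sigma\hra X$ be a neat embedding with a \emph{boundary dual}, that is, an embedded sphere $G\subset\partial X$ meeting $F(\partial\Sigma)$ in one transverse point. Put $\pi=\pi_1X$. The two-strand braid group $B_2(\Sigma)$ maps to $\pi_1\Sigma\wr\Z/2$, and so acts on the set $\pi$: the pair $(a,b)$ acts by $g\mapsto agb^{-1}$, and the swap acts by inversion. Define
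\[
\bD_F:=H_1\big(B_2(\Sigma);\Z[\pi]\big)\big/H_1(\mathbb{P}T\Sigma).
\]
Here the projectivized tangent bundle $\mathbb{P}T\Sigma$ represents the braids whose two strands stay close together, with coefficient $1\in\pi$. The double curves of a homotopy $h$ define a class $\Dax(h)\in\bD_F$, see Section~\ref{sec:invariants}.

\begin{thm}\label{thm:boundary}
If $F$ has a boundary dual, then $\Dax$ induces a bijection from the set of isotopy classes of embeddings homotopic to $F$ onto $\bD_F/\Dax\big(\pi_1(\Map(\Sigma,X),F)\big)$.
\end{thm}

For a disk, $\bD_F$ is the subgroup of $\Z[\pi\sm1]$ fixed by inversion, as in the classification of Kosanovi\'c and Teichner \cite{KT1}. Applied to the exterior of an \emph{arbitrary} dual $G\subset\inte M$, Theorem~\ref{thm:boundary} classifies surfaces up to isotopy supported away from $G$.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

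Surgery on $G$ turns $F$ into a surface $S$ in a 4--manifold $N$, with one boundary circle $u$ in the interior of $N$. We show that a homotopy of $S$ can be replaced by an isotopy as soon as its double curves are null-homologous in a covering space of the configuration space of $S$ (Proposition~\ref{prop:key}). The homotopy is allowed to pass through $u$. If $G$ is $\pi_1$-negligible, then $u$ lies in a ball. This lets us move any homotopy from $M$ to $N$, and it reduces the homology class to $\delta$.

The proof of Proposition~\ref{prop:key} shrinks $S$ onto a spine and applies Dax's theorem to the resulting family of boundary arcs. The use of a free boundary arc goes back to Cerf, and is the method by which Kosanovi\'c and Teichner treat disks \cite{KT1,KT2}. Cutting a surface along arcs to obtain a disk is used in \cite{LWXZ} and \cite{CK2}. It is pointed out in \cite{LWXZ} that the difficulty in general is the ambiguity caused by moving these arcs. We avoid computing that ambiguity: we show that each time a null-homology of the double curves crosses the spine, the crossing can be undone by changing the homotopy.

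\subsection{What remains open}

The class $\Dax(h)$ is defined for every homotopy between embedded surfaces, and it determines $\delta(h)$. The statement one would most like is that two surfaces with \emph{any} common dual $G\subset\inte M$ are isotopic if some homotopy in $M$ between them has $\Dax(h)=0$. For disks this question is raised in \cite{ST,KT1,Sch}. We have neither proved nor refuted it, even for disks. Our results establish it when $G$ is $\pi_1$-negligible, and for every $G$ after one connected sum with $S^2\times S^2$.

\section{Preliminaries on surfaces in 4--manifolds}\label{sec:prelim}

\subsection{Sheets}

For a map $f:\Sigma\to M$, let $\widehat\Sigma\to\Sigma$ be the pullback of the universal cover $\widetilde M$. It comes with a proper $\pi$-equivariant map $\hat f:\widehat\Sigma\to\widetilde M$, and its components are the sheets of $f$. A homotopy $h$ identifies the covers of all the maps $h_t$, and so lifts to a homotopy $\hat h_t:\widehat\Sigma\to\widetilde M$.

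The following is the form we need of an observation in \cite[Lem.~2.1]{ST}.

\begin{lem}\label{lem:sheets}
Let $R$ be an immersed dual for both $F_0$ and $F_1$, and let $\widetilde R$ be a lift of $R$. Any homotopy from $F_0$ to $F_1$ carries the sheet of $F_0$ that meets $\widetilde R$ to the sheet of $F_1$ that meets $\widetilde R$. In particular, a self-homotopy of $F_0$ fixes every sheet.
\end{lem}

\begin{proof}
The algebraic intersection number of a sheet with the compact sphere $\widetilde R$ is constant during the homotopy. At either end it is $\pm1$ for one sheet and $0$ for all others. Every sheet meets some lift of $R$.
\end{proof}

\subsection{Double curves}\label{sec:curves}

We need to allow part of the boundary of a surface to lie in the interior of the 4--manifold. Let $S$ be a compact connected surface and let $u\subset\partial S$ be empty, an arc, or a boundary circle. Let $v$ be the closure of $\partial S\sm u$. Consider embeddings $e:S\hra N$ in a connected 4--manifold with $e^{-1}(\partial N)=v$, transverse to $\partial N$. Homotopies $h$ between such embeddings are stationary near $\partial S$ and satisfy $h_t^{-1}(\partial N)=v$. They may move the interior of $S$ through $e(u)$. Put $\pi=\pi_1N$.

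Take the space of ordered pairs $(\hat x,\hat y)\in\widehat S\times\widehat S$ whose images in $S$ are distinct, with one image in $\inte S$ and the other in $\inte S\cup\inte u$. Add a point for each tangent ray of $\inte\widehat S$, as the limit of pairs that collide in that direction. Call the result $\widehat C$. The group $\pi\times\Z/2$ acts freely on $\widehat C$, by deck transformations and by exchanging the two points. The quotient
\[
C:=\widehat C/(\pi\times\Z/2)
\]
is a 4--manifold with boundary $\partial C=\Delta\sqcup U$. Here $\Delta=\mathbb{P}T(\inte S)$ consists of the added points, and $U$ consists of the pairs with a point over $u$. The interior of $C$ covers the space of unordered pairs in $\inte S$, with fiber $\pi$.

For a homotopy $h$, let $Z(h)\subset C\times I$ consist of the points $([\hat x,\hat y],t)$ with $\hat h_t(\hat x)=\hat h_t(\hat y)$, together with the points $(\ell,t)\in\Delta\times I$ with $dh_t(\ell)=0$. This set is compact, because $h_t$ is a fixed embedding near $\partial S$ and $\hat h_t(\hat x)\ne\hat h_t(g\hat x)$ for $g\neq1$. Near $\Delta$ it is the zero set of a difference quotient, which extends smoothly to $\Delta$.

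By multijet transversality (see \cite{Dax}), for generic $h$ the set $Z(h)$ is cut out transversely in $C\times I$ and in $\partial C\times I$. It is then a compact 1--manifold. Its endpoints in $\Delta$ are the cusps of the homotopy, and its endpoints in $U$ are the passages through $e(u)$. We orient it as a preimage of the diagonal of $\widetilde N\times\widetilde N$. This is well defined, since exchanging the two points preserves the orientation of $S\times S$ and that of the rank four normal bundle of the diagonal. Projecting to $C$ gives a class
\[
[Z(h)]\in H_1(C,\partial C).
\]
A generic deformation of $h$ with fixed ends sweeps out a homology, its \emph{trace}. So $[Z(h)]$ is invariant under such deformations. It is additive under concatenation and vanishes for isotopies.

Let $\eul(e)$ be the normal Euler number relative to a fixed trivialization over $\partial S$. Up to a universal sign, $Z(h)$ crosses a level $C\times t$ with the sign of the corresponding double point. A cusp that changes the signed number of double points by $\pm1$ changes the Euler number by $\mp2$, and no other event changes the Euler number. So for a homotopy from $e_0$ to $e_1$,
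\begin{equation}\label{eq:euler}
\text{the component of $\partial[Z(h)]$ in $H_0(\Delta)=\Z$ is }\pm\tfrac12\big(\eul(e_1)-\eul(e_0)\big).
\end{equation}

\subsection{Families of arcs}

We quote the following case of Dax's theorem \cite{Dax}. See \cite[Thm.~0.3]{Gab2} and \cite{KT2} for accounts in this form.

\begin{thm}\label{thm:dax}
Let $a_w:I\to N$, $w\in D^2$, be a generic family of arcs that agree with a fixed neat arc near $\partial I$ and are neatly embedded for $w\in\partial D^2$. Lift them to $\widetilde N$ with a common starting point. For $g\in\pi\sm 1$, let $n_g$ be the signed number of triples $(w,x,y)$ with $x<y$ and $\tilde a_w(x)=g\,\tilde a_w(y)$. If all $n_g$ vanish, then the loop $(a_w)_{w\in\partial D^2}$ is null-homotopic in the space $\Emb(I,N)$ of embedded arcs with this boundary condition.
\end{thm}

\section{The double curve invariants}\label{sec:invariants}

\subsection{Definitions}

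For neat surfaces we take $u=\emptyset$ and set
\[
\Dax(h):=[Z(h)]\in H_1(C,\Delta).
\]
Since $\Delta$ is connected, $H_1(C,\Delta)$ is the cokernel of $H_1(\Delta)\to H_1(C)$. By Shapiro's lemma this is the group $\bD_F$.

We return to general $u$. Call a point $[\hat x,\hat y]$ of $C$ \emph{mixed} if $\hat x$ and $\hat y$ lie in different sheets. The mixed points form a union $C_\mix$ of components of $C$. There is one further component $C_0$, and it contains $\Delta$. Let $Z_\mix(h)$ be the part of $Z(h)$ in $C_\mix\times I$.

Attach cells to $N$ to form a classifying space $B\pi$, with universal cover $E\pi\supset\widetilde N$, and put
\[
\cP:=(E\pi\times\cS^{(2)})/\pi,\qquad\text{so that}\qquad H_1(\cP)=H_1\big(\pi;\Z[\cS^{(2)}]\big).
\]
A mixed double point gives a point of $\cP$, namely $\hat h_t(\hat x)$ together with the sheets of $\hat x$ and $\hat y$. We call the resulting map $Z_\mix(h)\to\cP$ the \emph{mixed double curves} of $h$. If $u=\emptyset$, they are closed curves, and we define $\delta(h)\in H_1(\cP)=\bA_F$ to be their homology class.

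Since $\pi$ acts freely on $\widehat C/(\Z/2)$, there is an equivariant map from this space to $E\pi$. We choose it to send a pair with $\hat x$ over $u$ to $\hat e(\hat x)$. Together with the pair of sheets it defines a map
\[
\psi:C_\mix\longrightarrow\cP .
\]
Two equivariant maps from a free $\pi$-complex to $E\pi$ are equivariantly homotopic relative to any invariant subcomplex on which they agree. Therefore $\psi$, restricted to $Z_\mix(h)$, is homotopic rel endpoints to the mixed double curves. In particular, $\delta(h)$ is the image under $\psi_*$ of the mixed part of $\Dax(h)$.

If $F$ has an immersed dual, self-homotopies act trivially on $\bA_F$ by Lemma~\ref{lem:sheets}. So $\delta$ is a homomorphism on $\pi_1(\Map(\Sigma,M),F)$, and $\delta(F,F')$ is a well-defined isotopy invariant in its cokernel. Moreover,
\begin{equation}\label{eq:difference}
\delta(F,F')=\delta(F,F'')\iff\text{some homotopy $h$ from $F'$ to $F''$ has }\delta(h)=0 .
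\end{equation}
The same statements hold for $\Dax$ when $\partial\Sigma\neq\emptyset$, because a self-homotopy that is stationary on $\partial\Sigma$ acts as the identity on $\widehat\Sigma$.

\subsection{Collapse maps}

Let $B\subset\inte N$ be a 4--ball and let $\cP_B\subset\cP$ be its preimage. This is a disjoint union of balls, so $H_1(\cP)\to H_1(\cP,\cP_B)$ is injective. A \emph{collapse map} is a map $\kappa:M\to N$ that induces an isomorphism on $\pi_1$ and is an orientation preserving diffeomorphism over a neighborhood of $N\sm\inte B$. We use it to identify the fundamental groups, and the sheets of $F$ with those of $\kappa F$.

\begin{lem}\label{lem:collapse}
Let $h$ be a generic homotopy between neat embeddings in $M$, and make $\kappa h$ generic by a perturbation inside $\inte B$. Then the mixed double curves of $\kappa h$ represent the image of $\delta(h)$ in $H_1(\cP,\cP_B)$. If $\kappa h$ begins and ends with embeddings, then $\delta(\kappa h)=\delta(h)$.
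\end{lem}

\begin{proof}
The mixed double curves of $h$ and of $\kappa h$ coincide outside a compact subset of the interior of $\cP_B$. The last statement follows from the injectivity noted above.
\end{proof}

\subsection{Topological isotopies}

A compactness argument like the next one is used for disks by Cha \cite{Cha}.

\begin{lem}\label{lem:top}
If two smooth neat embeddings are joined by a continuous homotopy $h$, fixed on the boundary, through injective maps, then they are joined by a smooth generic homotopy with $\delta=0$.
\end{lem}

\begin{proof}
Lift a complete metric from $M$ to $\widetilde M$. Consider the triples $(\hat x,\hat y,t)$ for which $\hat x$ and $\hat y$ lie in different sheets and $d(\hat h_t\hat x,\hat h_t\hat y)\le1$. They form a compact set modulo $\pi$. Each $\hat h_t$ is injective, so the distance has a positive lower bound on this set. Hence a sufficiently close smooth approximation of $h$ has no mixed double points.
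\end{proof}

\subsection{Realization}

\begin{lem}\label{lem:realize}
Let $F:\Sigma\hra X$ have a boundary dual $G$. Every class in $H_1(C)$ is represented by $Z(h)$ for a sequence $h$ of finger moves and Whitney moves from $F$ to another embedding. For a class in $H_1(C_\mix)$, all double points of $h$ can be taken to be mixed.
\end{lem}

\begin{proof}
By iteration it suffices to realize a loop $\lambda$ in $\inte C$, based at $[\hat x,\hat y]$. Do a finger move along an arc that lifts to a path from $\widehat F(\hat y)$ to $\widehat F(\hat x)$. The resulting immersion $f$ has two double points of opposite signs, with preimages $\{x^\pm,y^\pm\}$. They define points $q^\pm\in C$ near the base point. The Whitney disk that undoes the finger move has boundary arcs $a$, from $x^+$ to $x^-$, and $b$, from $y^+$ to $y^-$. During the finger move the double points trace out the lift of the path $\tau\mapsto\{a(\tau),b(\tau)\}$ that joins $q^+$ to $q^-$.

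Move $\lambda$ so that it is based at $q^-$ and its configurations avoid $x^+$ and $y^+$. Choose an isotopy $\theta_s$ of $\Sigma$ that starts at the identity, fixes $x^+$, $y^+$ and a neighborhood of $\partial\Sigma$, and carries $\{x^-,y^-\}$ around the image of $\lambda$. Put $a'=\theta_1a$ and $b'=\theta_1b$. These are disjoint embedded arcs. The path $\tau\mapsto\{a'(\tau),b'(\tau)\}$ is homotopic to $\{a,b\}$ followed by the image of $\lambda$. So its lift starting at $q^+$ ends at $q^-$, which says that $f(a')\cup f(b')$ lifts to a closed curve in $\widetilde X$.

This Whitney circle therefore bounds an immersed disk $W$, which we clean up as in \cite[\S2.6]{ST}. Boundary twists make $W$ framed, and pushing down removes its self-intersections \cite[Ch.~1]{FQ}. Both operations only create intersections between $\inte W$ and $f$. Remove all such intersections by the Norman trick \cite{Nor}: tube $W$ into parallel copies of $G$ in a collar of $\partial X$, along disjoint arcs in the connected surface $\Sigma\sm(a'\cup b')$.

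The Whitney move on $W$ now yields an embedding. For the whole homotopy, $Z(h)$ is one circle, made from the lifts of $\{a,b\}$ and $\{a',b'\}$. It represents $[\lambda]$ up to a universal sign, and we replace $\lambda$ by its inverse if necessary.
\end{proof}

\section{From a homotopy to an isotopy}

We keep the setting of Section~\ref{sec:curves}, now with $u\ne\emptyset$. This section proves the following result, on which both classifications rest.

\begin{prop}\label{prop:key}
Let $u$ be an arc or a circle, and let $h$ be a homotopy between embeddings $e_0,e_1:S\hra N$. If $[Z(h)]=0$ in $H_1(C,\partial C)$, then $e_0$ and $e_1$ are isotopic relative to a neighborhood of $\partial S$.
\end{prop}

\subsection{Moving a null-homology off the spine}

We define a closed subset $T\subset C$ as follows.
\begin{itemize}
\item If $u$ is a circle, choose $z_0\in u$. Let $T$ consist of the pairs with a point over $z_0$. This is a surface in the 3--manifold $U$.
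\item If $u$ is an arc, choose disjoint neat arcs with endpoints in $\inte v$ that cut $S$ into a disk, and let $\Gamma$ be their union. Let $T$ consist of the pairs with both points over $\Gamma$, together with the part of $\Delta$ over $\Gamma$. This is the union of a surface in $\inte C$ and a surface in $\Delta$. The closure of the first meets the second in the curve of lines tangent to $\Gamma$.
\end{itemize}
For dimension reasons, $Z(h)$ misses $T\times I$ when $h$ is generic.

\begin{lem}\label{lem:moves}
If $[Z(h)]=0$ in $H_1(C,\partial C)$, then $h$ can be deformed, with fixed ends, so that $[Z(h)]=0$ in $H_1(C\sm T,\partial C\sm T)$.
\end{lem}

\begin{proof}
Put a 2--chain that bounds $Z(h)$ modulo $\partial C$ in general position. It meets $T$ in finitely many points. Each is a transverse intersection with $T\cap\inte C$, or a point where the boundary of the chain crosses $T\cap\partial C$ inside $\partial C$. None is a line tangent to $\Gamma$. Cutting out small disks and half-disks around these points shows that $[Z(h)]\in H_1(C\sm T,\partial C\sm T)$ is a sum of \emph{meridians} of $T$. A meridian is a small circle linking $T\cap\inte C$, or a small arc with both ends in $\partial C$ that steps over $T\cap\partial C$.

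A deformation of $h$ whose trace meets $T$ once, transversely, changes the class of $Z(h)$ by the corresponding meridian. It therefore suffices to find such a deformation for each of the points above, and for either sign. We may assume that $h_t$ equals a fixed generic immersion $f$ for all $t$ in an interval $J$. There are three cases.

(a) \emph{The point is $[\hat z_0,\hat y]\in U$.} The trace meets $T$ when an interior point of $S$ passes through $f(z_0)$. Choose an arc $\beta$ in $N$ from $f(y)$ to a point near $f(z_0)$, whose lift from $\hat f(\hat y)$ ends near $\hat f(\hat z_0)$. During $J$, let a small disk around $y$ run out along $\beta$, sweep out the boundary of a small 4--ball centered at $f(z_0)$, and return. Contracting this loop across the ball is a deformation that passes through $f(z_0)$ exactly once. Reversing the direction of time in $J$ reverses the sign.

(b) \emph{The point is $[\hat x,\hat y]\in\inte C$, with $x,y\in\Gamma$.} The arcs $f(\Gamma)$ are disjointly embedded. Choose an arc $\beta$, with interior disjoint from them, from $f(y)$ to the meridian 2--sphere of $f(\Gamma)$ at $f(x)$, whose lift from $\hat f(\hat y)$ ends near $\hat f(\hat x)$. During $J$, let a short piece of $\Gamma$ around $y$ run out along $\beta$, swing once around the meridian sphere, and return. Contract this loop across the 3--ball bounded by that sphere. This is a two-parameter family of immersed arcs with exactly one double point, and the direction of the swing determines its sign.

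By homotopy lifting, the direction in $S$ transverse to $\Gamma$ can be carried along as a nowhere zero normal field. So the deformation extends to $S$ without producing cusps on $\Gamma$.

(c) \emph{The point is a line $\ell\subset T_xS$, with $x\in\Gamma$ and $\ell$ transverse to $\Gamma$.} Choose a vector field $\eta$ along $\Gamma$, transverse to $\Gamma$, with $\eta(x)\in\ell$. Keeping $h$ fixed on $\Gamma\times I$, we may alter $dh_t(\eta)$ arbitrarily over a small square in $\Gamma\times J$. Its component normal to $f(\Gamma)$ is a nowhere zero section of a bundle of rank three. Change this section by either generator of $\pi_2S^2$, through a deformation with a single transverse zero, located over $x$. Let the tangential component vanish at that moment too. Then exactly one cusp crosses $\Gamma$, and its kernel is $\ell$.

In each case, a final small perturbation makes the deformation generic and preserves the single transverse crossing.
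\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

By \eqref{eq:euler} we have $\eul(e_0)=\eul(e_1)$. Apply Lemma~\ref{lem:moves}, and choose a 2--chain $\xi$ in $C\sm T$ that bounds $Z(h)$ modulo $\partial C$. Let $K\subset C\sm T$ be the compact union of the support of $\xi$ and the projection of $Z(h)$.

\medskip\noindent\emph{Step 1: Reduction to the case of an arc.} Suppose that $u$ is a circle. The points of $S$ that occur in $K$ form a compact set not containing $z_0$. Also, no interior point of $S$ is ever mapped to $e_0(z_0)$. So a small ball around $e_0(z_0)$ meets the homotopy only in a stationary half-disk around $z_0$, and no point of this half-disk occurs in $K$. Remove the ball from $N$ and the half-disk from $S$. This does not change $\pi$. Now $u$ is an arc, and $\xi$ is still a null-homology. An isotopy of the smaller surface extends over the half-disk. So it suffices to treat arcs, and from now on $u$ is an arc, with $\xi$ and $K$ chosen as above for this case.

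\medskip\noindent\emph{Step 2: A family of arcs.} Since $K$ is compact and misses $T$, there are neighborhoods $O$ of $\Gamma\cup v$ and $O'$ of $v$ in $S$ such that no configuration in $K$ has both points in $O$, and none has a point in $O'$. In particular, every $h_t$ is an injective immersion on $O$.

The arcs $\Gamma$ cut $S$ into a disk, so $S$ can be shrunk into $O$ by pushing $u$ inward. That is, there is an isotopy of embeddings $\rho_s:S\to S$, all equal to the identity near $v$, such that
\[
\rho_0=\mathrm{id},\qquad\rho_1(S)\subset O,\qquad\rho_s(u)\cap\partial S\subset O'\ \text{ for }s>0 .
\]
Consider the arcs
\[
a_{s,t}:=h_t\circ\rho_s|_u,\qquad(s,t)\in I^2 .
\]
They are embedded for $t=0,1$ because $e_0$ and $e_1$ are embeddings, for $s=0$ because $h$ is stationary on $u$, and for $s=1$ by the choice of $O$.

\medskip\noindent\emph{Step 3: The counts $n_g$ of this family vanish.} Fix a lift of $u$ to $\widehat S$, and lift $\rho_s$ starting from the identity. Let $Q$ be the open set of triples $(x,y,s)$ with $x<y$ in $u$, $0<s<1$, and $\rho_s(x),\rho_s(y)\in\inte S$. For $g\neq1$ define
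\[
\Phi_g:Q\to\inte C,\qquad\Phi_g(x,y,s)=[\hat\rho_s\hat x,\;g\,\hat\rho_s\hat y].
\]
We claim that $\Phi_g^{-1}(K)$ is compact. A sequence in it has a subsequence converging to some $(x,y,s)$ with $x\le y$ and $0\le s\le1$, and the images may be assumed to converge in $K$. We check that the limit lies in $Q$.
\begin{itemize}
\item If $x=y$, the images do not converge in $C$, since $g\neq1$.
\item If $s=0$, both points lie on $u$, and such pairs are not in $C$.
\item If $s=1$, both points lie in $O$, which is impossible in $K$.
\item If $s>0$ and one of the points lies on $\partial S$, then it lies in $O'$, which is also impossible in $K$.
\end{itemize}
This proves the claim. In general position, the preimage of $\xi$ under $\Phi_g$ is therefore a compact 1--chain. Since $\Phi_g$ misses $\partial C$, the boundary of this chain is the preimage of $Z(h)$. So the intersection number of $\Phi_g$ with $Z(h)$ is zero.

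Up to an overall sign, this number is $n_g$. Indeed, both are the intersection number of the diagonal of $\widetilde N\times\widetilde N$ with the map
\[
(x,y,s,t)\longmapsto\big(\hat h_t\hat\rho_s\hat x,\;g\,\hat h_t\hat\rho_s\hat y\big),
\]
and all the intersections lie over $Q$ because no configuration in $K$ has a point in $O'$. By Theorem~\ref{thm:dax}, the loop of arcs $a_{s,t}$, $(s,t)\in\partial I^2$, is null-homotopic in $\Emb(u,N)$.

\medskip\noindent\emph{Step 4: The isotopy.} Let $\cE$ be the space of embeddings $e:S\hra N$ with $e^{-1}(\partial N)=v$ that agree with $e_0$ near $v$. Let $\cA$ be the space of embedded arcs $u\hra N$ with a nowhere zero normal vector field, standard near $\partial u$. Restriction to $u$, together with the inward derivative, is a fibration $\cE\to\cA$. Its fiber through $e_0$ is weakly equivalent to the space of embeddings that agree with $e_0$ near all of $\partial S$. These are the isotopy extension theorem and the uniqueness of collars, in families; see \cite{Cerf,KT2}.

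The three paths $e_0\rho_s$, $h_t\rho_1$ and $e_1\rho_{1-s}$ join to a path $\omega$ in $\cE$ from $e_0$ to $e_1$. It projects to a loop $\bar\omega$ in $\cA$, and it suffices to show that $\bar\omega$ is null-homotopic. Forgetting the vector field is a fibration $\cA\to\Emb(u,N)$ with fiber $\Omega S^2$. By Step~3, $\bar\omega$ comes from some $n\in\pi_1\Omega S^2=\Z$.

For any loop in $\cA$, the planes normal to both the arc and the vector field form an oriented bundle over $u\times S^1$, trivialized over $\partial u\times S^1$. Its Euler number is a homotopy invariant of the loop. On the image of $n$ it equals $\pm2n$, since the bundle is then pulled back from $TS^2$ by a map of degree $n$. On $\bar\omega$ it equals $\pm(\eul(e_1)-\eul(e_0))=0$, because the normal bundles of the embeddings in $\omega$ form a bundle over $S\times I$, whose Euler number on $\partial(S\times I)$ vanishes. Hence $n=0$, and $e_0$ and $e_1$ lie in the same component of the fiber. \qed

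\section{Proofs of Theorems~\ref{thm:boundary} and~\ref{thm:main}}

\subsection{Filling in the dual}\label{sec:filling}

We use the handle trick of \cite{KT1}. Let $u$ be an interval or a circle, and suppose that $S^2\times u\subset\partial X$ meets the boundary of a neat surface in $pt\times u$. Form
\[
N:=X\cup(D^3\times u).
\]
Then $\pi_1N=\pi_1X$. Adding the radial strip from $pt\times u$ to $0\times u$ extends the surface to a surface $S\subset N$ of the kind considered in Section~\ref{sec:curves}.

If two such extensions are isotopic relative to a neighborhood of $\partial S$, then the original surfaces are isotopic in $X$. Indeed, by compactness the isotopy meets a thin tubular neighborhood of $0\times u$ only in the stationary radial strip. Expanding this neighborhood radially to $D^3\times u$ pushes the isotopy into $X$.

\subsection{Proof of Theorem~\ref{thm:boundary}}

The map is surjective by Lemma~\ref{lem:realize}, since $H_1(C)\to\bD_F$ is onto. For injectivity, by the analogue of \eqref{eq:difference}, it suffices to consider a homotopy $h$ with $\Dax(h)=0$. Apply Section~\ref{sec:filling} to a neighborhood $G\times I\subset\partial X$, and extend $h$ by the stationary strip. The inclusion $\Sigma\subset S$ induces an inclusion of configuration spaces, which carries a null-homology of $Z(h)$ to one for the extended homotopy. Proposition~\ref{prop:key} gives the isotopy. \qed

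\subsection{Null-homotopic boundary circles}

The next lemma explains why $\delta$ is the only invariant that survives when $G$ is $\pi_1$-negligible.

\begin{lem}\label{lem:homology}
Suppose that $u$ is a circle and that $e_0(u)$ lies in a ball $B\subset\inte N$. Let $h$ be a generic homotopy from $e_0$ to $e_1$ whose mixed double curves represent zero in $H_1(\cP,\cP_B)$. If $\eul(e_0)=\eul(e_1)$, then $[Z(h)]=0$ in $H_1(C,\partial C)$.
\end{lem}

\begin{proof}
Since $e_0(u)$ is null-homotopic, a collar $A$ of $u$ in $S$ lifts homeomorphically to $\widehat S$, and $\pi$ permutes its lifts simply transitively. Every sheet contains such a lift. For sheets $\sigma$ and $\sigma'$, possibly equal, let $\widehat C(\sigma,\sigma')$ be the part of $\widehat C$ over $\sigma\times\sigma'$. It is connected.

\medskip\noindent\emph{Claim: $H_1(\widehat C(\sigma,\sigma'))$ is generated by loops lying over $U$.}

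The interior of $\widehat C(\sigma,\sigma')$ is obtained from $\inte\sigma\times\inte\sigma'$ by removing the surface $\Theta$ of pairs with equal image in $S$. Loops in which one point moves while the other rests over $u$ generate $H_1(\sigma\times\sigma')$. The kernel of the map to this group is generated by the meridians of the components of $\Theta$.

Each component of $\Theta$ covers $\inte S$, so its meridian can be slid into a copy of the ordered configuration space of the annulus $A$. There it is a small loop of $x$ around a fixed point $y\in\inte A$. In $A\sm y$ this loop is homologous to $\pm(u-u')$, where $u'$ is a parallel of $u$ on the other side of $y$. The loop in which $x$ runs around $u$ lies over $U$. The loop in which $x$ runs around $u'$ lies over $U$ once we push $y$ out to $u$. This proves the claim.

\medskip\noindent\emph{The mixed components.} Put $U_\mix=U\cap C_\mix$. The map $\psi$ induces a commutative diagram with exact rows:
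\[
\begin{array}{ccccccc}
H_1(U_\mix)&\to&H_1(C_\mix)&\to&H_1(C_\mix,U_\mix)&\to&H_0(U_\mix)\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
0&\to&H_1(\cP)&\to&H_1(\cP,\cP_B)&\to&H_0(\cP_B).
\end{array}
\]
Fix a lift $\hat u$ of $u$, in a sheet $\sigma_0$. The components of $U_\mix$ are the sets $\hat u\times\inte\sigma$ with $\sigma\neq\sigma_0$. Using the lift of $B$ that contains $\hat e_0(\hat u)$, the components of $\cP_B$ are indexed by $\cS^{(2)}$. The right vertical map is $\sigma\mapsto\{\sigma_0,\sigma\}$, so it is injective.

The components of $C_\mix$ and of $\cP$ are both indexed by $\cS^{(2)}/\pi$. The component of $C_\mix$ belonging to $\{\sigma,\sigma'\}$ is the quotient of $\widehat C(\sigma,\sigma')$ by a free action of $\Stab_\pi\{\sigma,\sigma'\}$, and $\psi$ induces the corresponding surjection of its fundamental group onto this stabilizer. Hence
\begin{equation}\label{eq:exact}
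\bigoplus H_1\big(\widehat C(\sigma,\sigma')\big)\longrightarrow H_1(C_\mix)\xrightarrow{\ \psi_*\ }H_1(\cP)\longrightarrow0
\end{equation}
is exact. By the claim, the kernel of $\psi_*$ lies in the image of $H_1(U_\mix)$. A diagram chase now shows that the third vertical map is injective. So the mixed part of $[Z(h)]$ vanishes.

\medskip\noindent\emph{The component $C_0$.} This is the quotient of $\widehat C(\sigma_0,\sigma_0)$ by $\Stab_\pi(\sigma_0)\times\Z/2$. The preimage of $\Delta$ in $\widehat C(\sigma_0,\sigma_0)$ is the unit tangent bundle of $\inte\sigma_0$, which is connected. So $\pi_1\Delta$ surjects onto this covering group. Together with the claim, this shows that $H_1(\partial C_0)\to H_1(C_0)$ is onto.

Now $\partial C_0$ has two components, $\Delta$ and $\hat u\times\inte\sigma_0$. A class in $H_1(C_0,\partial C_0)$ is therefore determined by the component of its boundary in $H_0(\Delta)$. For $Z(h)$ this component is zero by \eqref{eq:euler}.
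\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Choose a tubular neighborhood $\nu G=G\times D^2$ that meets $F$ in a normal disk $F(D)$, where $D\subset\Sigma$ has center $z$. Let $X$ be the closure of $M\sm\nu G$. By hypothesis $\pi_1X=\pi$.

\medskip\noindent\emph{Surjectivity.} The surface $F(\Sigma\sm\inte D)\subset X$ has the boundary dual $G\times pt$, and it has the same sheets as $F$. The map $\psi_*:H_1(C_\mix)\to\bA_F$ is onto, by the covering space argument that gave \eqref{eq:exact}. So Lemma~\ref{lem:realize} realizes every element of $\bA_F$ as $\delta(h)$, for a homotopy $h$ in $X$. Its end, together with $F(D)$, is an embedding dual to $G$.

\medskip\noindent\emph{Injectivity.} By \eqref{eq:difference}, we must show that $F_0$ and $F_1$ are isotopic if both are dual to $G$ and some homotopy $h$ between them has $\delta(h)=0$. They meet $G$ with the same sign. After isotopies through surfaces dual to $G$, we may assume that they agree near $D$ and meet $\nu G$ only in the normal disk.

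We first make $h$ stationary near $D$. By Lemma~\ref{lem:sheets}, the loop $t\mapsto h_t(z)$ represents an element of $F_{1*}\pi_1(\Sigma,z)$. Follow $h$ by an isotopy $F_1\theta_s$, where $\theta_s$ pushes $D$ around a loop in $\Sigma$ representing the inverse element, and $\theta_1$ is the identity near $D$. This replaces $F_1$ by $F_1\theta_1$, does not change $\delta(h)$, and makes the track of $z$ null-homotopic. Restriction of maps from $\Sigma$ to a disk is a fibration, and the space of maps from a disk to $M$ is homotopy equivalent to $M$. So $h$ can be deformed, with fixed ends, to a generic homotopy that is stationary near $D$.

Now form $N=X\cup(D^3\times S^1)$ as in Section~\ref{sec:filling}. The circle $u=0\times S^1$ is homotopic to a meridian of $G$, so it is null-homotopic. Since $N$ has dimension four, $u$ is isotopic to a small circle, and hence $D^3\times S^1$ lies in the interior of a ball $B\subset N$.

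Define a collapse map $\kappa:M\to N$ as follows. On $X$ it is the identity. It sends an outer collar of the normal disk $F_0(D)$ onto the radial strip. Over the rest of $\nu G$ it is any extension with values in $\inte B$; one exists because $\inte B$ is contractible. Let $S\subset\Sigma$ be the union of $\Sigma\sm\inte D$ with that collar. Then $e_i:=\kappa F_i|_S$ are the extended surfaces of Section~\ref{sec:filling}, and $h':=\kappa h|_{S\times I}$ is a homotopy between them that is stationary near $\partial S$.

Make $h'$ generic by a perturbation inside $\inte B$. The discarded disk $\Sigma\sm S$ is mapped into $\inte B$ at all times, so discarding it does not affect the double curves outside $\inte B$. By Lemma~\ref{lem:collapse}, the mixed double curves of $h'$ represent the image of $\delta(h)=0$ in $H_1(\cP,\cP_B)$.

The homotopic embeddings $F_0$ and $F_1$ have equal normal Euler numbers, since these are homological self-intersection numbers. As they agree near $D$, it follows that $\eul(e_0)=\eul(e_1)$. Lemma~\ref{lem:homology} now gives $[Z(h')]=0$. By Proposition~\ref{prop:key} and Section~\ref{sec:filling}, the surfaces $F_0$ and $F_1$ are related by an isotopy supported in $X$. If they agreed near $G$ from the start, the only other change made was the reparametrization by $\theta_1$. This proves the last sentence of the theorem as well. \qed

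\section{Proofs of Theorem~\ref{thm:stable} and the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Clearly (2) implies (3). Assume (3). By Lemma~\ref{lem:top} there is a smooth homotopy $h$ in $M\#V$ with $\delta(h)=0$. There is a collapse map $\kappa:M\#V\to M$ that is the identity on both surfaces, and $\delta(\kappa h)=0$ by Lemma~\ref{lem:collapse}. This gives (1).

Assume (1), and choose a generic homotopy with $\delta=0$. It misses a small ball, and we form the connected sum there, so it also has $\delta=0$ in $M\#Y$. Following the strategy of \cite{AKMRS}, we construct a common dual in $M\#Y$.

First we make $R$ an immersed dual for both surfaces. Fix a lift $\widetilde R$. Since $F'$ is homotopic to $F$, the algebraic intersection number of $\widetilde R$ with one sheet of $F'$ is $\pm1$, and with every other sheet it is zero. So all but one of the points of $R\cap F'$ can be grouped into pairs of opposite sign with null-homotopic Whitney circles.

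For one such pair, choose the Whitney circle disjoint from $F$, and let $W$ be a generic disk that it bounds. Tubing $W$ into copies of $R'$ makes its interior disjoint from $F'$. Then isotope $F$ off $W$, by finger moves along arcs in $W$ that cross the Whitney arc on $F'$. These arcs can be chosen to miss $R$, so $R\cap F$ is unchanged. The Whitney move across $W$ is now a homotopy of $R$ that removes two points of $R\cap F'$ and creates only self-intersections of $R$. For this, $W$ need not be embedded or framed. Repeating the process, we arrive at an immersed sphere, still called $R$, that meets each of $F$ and $F'$ once. All of this can be done away from the connected sum ball.

In $M\#Y$, tube $R$ to a section of the bundle $Y\to S^2$ along an arc that misses $F\cup F'$. By the choice of $Y$, the resulting sphere has even normal Euler number. Add cusps to make this number zero. A fiber of $Y$ is a dual for this sphere and misses $F\cup F'$. Remove all double points by tubing into parallel fibers, along arcs that avoid the intersection points with $F\cup F'$. Since the fibers are framed, the normal Euler number remains zero.

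The result is a common dual $G$ for $F$ and $F'$. A further fiber meets $G$ once, so $G$ is $\pi_1$-negligible. Theorem~\ref{thm:main} now gives (2).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:unique} and~\ref{cor:top}]
If $\Lambda=\pi$, there is only one sheet, so $\bA_F=0$. If $\Lambda$ is malnormal, the stabilizer of each pair of sheets has order at most two, so $\bA_F=0$ when $\pi$ has no 2-torsion. In both cases Theorem~\ref{thm:main} applies. Corollary~\ref{cor:top} follows from Lemma~\ref{lem:top} and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:example}]
The dual $G$ is $\pi_1$-negligible, since it meets a parallel of $S^2\times pt$ once. We have $\pi=\pi_1\Sigma\times\Z^2$ and $\Lambda=\pi_1\Sigma$, and $\pi$ acts on $\cS=\Z^2$ by translations. The orbits of pairs are indexed by $(\Z^2\sm0)/\pm$, and each pair has stabilizer $\Lambda$. So $\bA_F$ is the stated group.

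Let $j$ be a self-homotopy of $F$. The track of a base point under $j$ centralizes $\Lambda$, and it lies in $\Lambda$ by Lemma~\ref{lem:sheets}. Since $\Lambda$ has trivial center, the track is null-homotopic. Choose a collapse map $\kappa:M\to\Sigma\times T^2$ for which $\kappa F$ is the inclusion of $\Sigma\times pt$. The target is aspherical, so the loop $\kappa j$ is null-homotopic. Hence $\delta(j)=\delta(\kappa j)=0$ by Lemma~\ref{lem:collapse}, and Theorem~\ref{thm:main} gives the bijection. The statement about connected sums follows from Theorem~\ref{thm:stable}.

By the proof of surjectivity, each isotopy class is reached from $F$ by a regular homotopy $h$ with no triple points and with only mixed double points. Fix a translation invariant total order on $\Z^2$. At each double point it distinguishes an upper and a lower preimage. The upper and the lower preimages form two disjoint compact subsets of $\Sigma\times(0,1)$. Choose a smooth function $\varphi:\Sigma\times I\to\R$ that equals $1$ on the first set, and equals $0$ on the second set and on $\Sigma\times\partial I$. Then $(h_t,\varphi_t)$ is an isotopy in $M\times\R$.
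\end{proof}

\begin{thebibliography}{AKMRS}

\bibitem[AKMRS]{AKMRS} D.~Auckly, H.~J.~Kim, P.~Melvin, D.~Ruberman and H.~Schwartz, \emph{Isotopy of surfaces in 4-manifolds after a single stabilization}, Adv. Math. 341 (2019), 609--615.

\bibitem[Ce]{Cerf} J.~Cerf, \emph{Topologie de certains espaces de plongements}, Bull. Soc. Math. France 89 (1961), 227--380.

\bibitem[Ch]{Cha} J.~C.~Cha, \emph{A homological approach to Dax invariants}, arXiv:2610.30837.

\bibitem[CK1]{CK1} J.~C.~Cha and B.~Kim, \emph{Light bulb smoothing for topological surfaces in 4-manifolds}, J. Eur. Math. Soc. (2025), published online.

\bibitem[CK2]{CK2} J.~C.~Cha and B.~Kim, \emph{Smoothing topological isotopy of surfaces in 4-manifolds with a boundary geometric dual}, arXiv:2609.28598.

\bibitem[D]{Dax} J.-P.~Dax, \emph{\'Etude homotopique des espaces de plongements}, Ann. Sci. \'Ecole Norm. Sup. (4) 5 (1972), 303--377.

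\bibitem[FQ]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[G1]{Gab1} D.~Gabai, \emph{The 4-dimensional light bulb theorem}, J. Amer. Math. Soc. 33 (2020), 609--652.

\bibitem[G2]{Gab2} D.~Gabai, \emph{Self-referential discs and the light bulb lemma}, Comment. Math. Helv. 96 (2021), 483--513.

\bibitem[GOP]{GOP} D.~Galvin, P.~Orson and M.~Powell, \emph{Smooth stable isotopy of topologically isotopic surfaces}, arXiv:2606.06299.

\bibitem[KT1]{KT1} D.~Kosanovi\'c and P.~Teichner, \emph{A new approach to light bulb tricks: disks in 4-manifolds}, Duke Math. J. 173 (2024); arXiv:2209.12015.

\bibitem[KT2]{KT2} D.~Kosanovi\'c and P.~Teichner, \emph{A space level light bulb theorem in all dimensions}, Comment. Math. Helv. 99 (2024).

\bibitem[LWXZ]{LWXZ} J.~Lin, W.~Wu, Y.~Xie and B.~Zhang, \emph{Dax invariants, light bulbs, and isotopies of symplectic structures}, arXiv:2501.16083.

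\bibitem[Ni]{Niu} W.~Niu, \emph{Surface concordance in 4-manifolds and isotopy in products with $\R$}, arXiv:2606.29122.

\bibitem[No]{Nor} R.~A.~Norman, \emph{Dehn's lemma for certain 4-manifolds}, Invent. Math. 7 (1969), 143--147.

\bibitem[ST]{ST} R.~Schneiderman and P.~Teichner, \emph{Homotopy versus isotopy: spheres with duals in 4-manifolds}, Duke Math. J. 171 (2022); arXiv:1904.12350.

\bibitem[S]{Sch} H.~R.~Schwartz, \emph{A 4-dimensional light bulb theorem for disks}, arXiv:2109.13397.

\bibitem[Y]{You} Q.~You, \emph{On the Dax invariants of $S^2$-bundles over surfaces}, arXiv:2607.04695.

\end{thebibliography}

\end{document}
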